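\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newdefinition{defi}{Definition}
\newproof{proof}{Proof}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{frontmatter}
\title{Closed form monodromy of the one dimensional Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all rational potentials whose monodromy and Stokes data have a closed form as functions of the energy, where any solution of an algebraic differential equation counts as a closed form. They are exactly the Darboux transforms of the oscillator, Coulomb, Bessel and Airy potentials, and their data are elementary. For every other rational potential, the trace of some product of monodromy or Stokes matrices is hypertranscendental. It follows that the potentials which are isomonodromic in the energy are the bispectral ones. We also prove that no differentially algebraic function in a Hardy field gives infinitely many energy levels of a polynomial anharmonic oscillator.
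\end{abstract}
\end{frontmatter}

\section{Introduction}

This article concerns the equation
\begin{equation}\label{eq}
\psi''=(V(x)-E)\psi,\qquad V\in\C(x),
\end{equation}
and the question of which potentials $V$ are exactly solvable. The usual boundary problems for \eqref{eq} are conditions on its monodromy and Stokes matrices, so computing a spectrum requires these matrices as functions of $E$. They are known for the harmonic oscillator, the Coulomb potential and a few related families. It is commonly believed that no formula exists for any other rational potential, beginning with $x^4$. Our aim is to turn this belief into a theorem.

Existing classifications start from a hypothesis on the eigenfunctions. These are assumed to be Liouvillian in \cite{AMW}, polynomial in \cite{GGM}, and bispectral or single valued in \cite{DG,Ob}; see \cite{GM} for recent work on the last condition. The notion closest to ours is Combot's.

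\begin{defi}[\cite{Co}]
The potential $V$ is quantum integrable if, for each $E$, the solutions of \eqref{eq} are rigid functions. These are built by field operations and algebraic pullbacks from operators whose monodromy is fixed by their local data and their Galois group.
\end{defi}

Combot lists these potentials and proposes them as the ones with a computable spectrum. Three points remain open.
\begin{itemize}
\item Rigidity is a sufficient condition for computing the monodromy. Nothing shows that it is necessary.
\item Even the potentials with constant monodromy are not known. Finding them is posed as a problem at the end of \cite{Co}.
\item Differential Galois theory, including its parameterized version \cite{CS}, treats functions of $E$ as constants. It does not tell which functions of $E$ the monodromy entries are.
\end{itemize}

We therefore put the condition on the monodromy itself and assume nothing about the eigenfunctions. An analytic function is \emph{differentially algebraic} (D-algebraic) if it satisfies a nontrivial polynomial differential equation, and \emph{hypertranscendental} otherwise. D-algebraic functions form a field, stable under composition, inversion and integration. It contains the Liouvillian, hypergeometric, Heun, elliptic and Painlev\'e functions.

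\begin{defi}
A \emph{monodromy invariant} of $V$ is the trace of a word in the monodromy and Stokes matrices of \eqref{eq}, seen as a function of $E$. We say that $V$ has \emph{closed form monodromy} if all these functions are D-algebraic.
\end{defi}

Call $V$ a \emph{Darboux transform} of $V_0$ if $(-\partial^2+V)\mathcal D=\mathcal D(-\partial^2+V_0)$ for some nonzero differential operator $\mathcal D$ with rational coefficients. Call $V$ \emph{classical} if, after an affine change of $x$ and of $E$, it is a Darboux transform of one of
\[
x^2+\frac{\alpha}{x^2},\qquad \frac{c}{x}+\frac{\alpha}{x^2},\qquad x\qquad\qquad(\alpha,c\in\C).
\]
These are the families of \cite{Co}, where the opposite sign is used for $V$.

\begin{thm}\label{main}
For $V\in\C(x)$ the following are equivalent.
\begin{enumerate}
\item[(i)] $V$ has closed form monodromy.
\item[(ii)] All monodromy invariants of $V$ are elementary functions of $E$.
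\item[(iii)] $V$ is classical.
\end{enumerate}
\end{thm}

The constant case answers Combot's question.

\begin{cor}\label{iso}
The monodromy invariants of $V$ are independent of $E$ if and only if $V$ is affine or, up to shifts of $x$ and $E$, a Darboux transform of $\alpha/x^2$. These are the bispectral potentials of Duistermaat and Gr\"unbaum.
\end{cor}

The method also applies to the eigenvalues. A Hardy field is a field of germs of smooth real functions at $+\infty$ which is closed under differentiation. Every germ obtained by real algebraic operations, exponentials, logarithms and integrals lies in one and is D-algebraic.

\begin{thm}\label{levels}
Let $V$ be a real polynomial of even degree $d\ge4$ with positive leading coefficient, and let $E_0<E_1<\cdots$ be its eigenvalues on $\R$. If $f$ is D-algebraic and lies in a Hardy field, then $f(n)=E_n$ for only finitely many $n$.
\end{thm}

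Section 2 gives a criterion for hypertranscendence. Section 3 contains the estimates for large $E$ needed to apply it. Theorem \ref{main} is proved in section 4, and Theorem \ref{levels} in section 5.

\medskip\noindent\textbf{Remarks}\\
The proof identifies the hypertranscendental invariants. For instance, the trace of the monodromy around any pole of order at least $3$ is one.\\
Traces are the natural objects here. A single Stokes multiplier depends on a normalization, and for $x^2$ it already involves the Gamma function, which is hypertranscendental by H\"older's theorem \cite{Ho}.\\
Several tools are borrowed. Lemma \ref{watson}(a) is a form of the relative Watson lemma of Malgrange and Ramis \cite{MR}. The map $\Sigma$ below is \'Ecalle's Stokes automorphism, and the use of the linearized equation comes from his bridge equation \cite{Ec}. Lemma \ref{flip} is the jump formula of Voros \cite{Vo} and Delabaere, Dillinger and Pham \cite{DDP}, written with Wronskians as in \cite{GMN}. When all poles have trivial monodromy, the classification of decaying and quadratic potentials is due to \cite{DG,Ob}.

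\section{Closed form monodromy}

\subsection{Monodromy invariants}

Write $a\wedge b=ab'-a'b$. For solutions $a,b,c,r$, and $M\in SL_2$ of trace $t$, we have
\begin{gather}
(a\wedge c)(b\wedge r)=(a\wedge b)(c\wedge r)+(a\wedge r)(b\wedge c),\label{pl}\\
[a,c]=[a,b]+[b,c],\quad\text{where } [a,b]=\frac{a\wedge b}{(a\wedge r)(b\wedge r)},\label{add}\\
(a\wedge Ma)(b\wedge Mb)=(a\wedge b)^2-t\,(a\wedge b)(Ma\wedge b)+(Ma\wedge b)^2.\label{trace}
\end{gather}
We call $r$ the pivot in \eqref{add}.

After an affine change, either $V=x^d(1+O(1/x))$ with $d\ge1$, or $V(\infty)=0$. There are then $n=d+2$ or $n=2$ Stokes sectors at infinity \cite{Si}. On the universal cover, number them counterclockwise by $j\in\Z$, with sector $0$ around the positive axis if $d\geq1$. Each carries a subdominant solution $\psi_j$. Put $W_{i,j}=\psi_i\wedge\psi_j$ and normalize by $W_{j,j+1}=1$, which leaves the freedom $\psi_j\mapsto c^{(-1)^j}\psi_j$. Set $C_j=W_{j-1,j+1}$ and $T_j=C_jC_{j+1}$. Then $\psi_{j-1}+\psi_{j+1}=C_j\psi_j$, and
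\begin{equation}\label{cont}
W_{j-1,j+2}=T_j-1,\qquad W_{j-1,j+3}=C_jC_{j+1}C_{j+2}-C_j-C_{j+2}.
\end{equation}
The Stokes matrix $\mathsf S_j$ fixes $\psi_j$ and sends $\psi_{j-1}$ to $-\psi_{j+1}$. Since
\[
\tr \mathsf S_j\mathsf S_{j+1}=2-T_j,
\]
the $T_j$ are D-algebraic when $V$ has closed form monodromy. They are entire in $E$, or in $\log E$ if $V(\infty)=0$.

Let $(N\psi)(x)=\psi(e^{-2\pi i}x)$ be the monodromy near infinity. For even $n$,
\begin{equation}\label{mu}
N\psi_j=\mu^{(-1)^j}\psi_{j+n},\qquad C_{j+n}=\mu^{2(-1)^j}C_j,
\end{equation}
where $\mu$ is the formal monodromy. A pole is called \emph{trivial} if its order is at most $2$ and its monodromy is the identity for all $E$.

\subsection{Asymptotic functions}

Let $z\to\infty$ on the Riemann surface of the logarithm, and put $\varphi=\arg z$. All estimates are locally uniform in $\varphi$. We need functions which are known only up to errors smaller than every exponential.

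\begin{defi}
An \emph{asymptotic function} $f$ on an open interval $I$ consists, for each $R>0$, of an open cover of $I$ and of holomorphic functions $f_R$ on the corresponding sectors, for large $|z|$. We require that $f_R=O(e^{C|z|})$ with $C$ independent of $R$, and that any two representatives $f_R,f_{R'}$ differ by $O(e^{-\min(R,R')|z|})$ on their common domain. We write $f=0$ if $f_R=O(e^{-(R-1)|z|})$ for all $R$.
\end{defi}

Asymptotic functions form a differential ring, by Cauchy's inequalities. The indicator of $f$ is
\[
h_f(\varphi)=\lim_{R\to\infty}\ \limsup_{r\to\infty}\ r^{-1}\log|f_R(re^{i\varphi})|.
\]
We call $f$ \emph{tame} if $h_f\le0$ on $I$, a \emph{unit} if $f$ and $1/f$ are tame, and \emph{small} at $\varphi$ if $h_f(\varphi)<0$. We write $f\preceq e^{cz}$ if $fe^{-cz}$ is tame. We write $f\asymp e^{cz}$, and call $f$ \emph{pure}, if $fe^{-cz}$ is a unit.

A D-algebraic function always satisfies an equation with constant coefficients. We call an element of a differential $\C$-algebra D-algebraic when it satisfies such an equation.

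\begin{lem}\label{watson}
Let $I$ have length greater than $\pi$, and let $f,u,v$ be tame on $I$.
\begin{enumerate}
\item[(a)] If $f$ is small at one point of $I$, then $f=0$.
\item[(b)] If $F$ is a D-algebraic holomorphic function and $Fe^{-cz}-f$ is small at one point of $I$, then $f$ is D-algebraic.
\item[(c)] If $uv\ne0$ and $u'v-uv'=\omega uv$ with $\omega\in\C$, then $\omega=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Near a point where $h_f$ is finite, it is the indicator of some $f_R$. So it is continuous and trigonometrically convex there \cite[Lecture 8]{Le}. It tends to $-\infty$ at every point where it equals $-\infty$, whereas a trigonometrically convex function is bounded below on bounded intervals. Hence either $h_f\equiv-\infty$, and then $f=0$, or $h_f$ is finite and trigonometrically convex on $I$. In the latter case, if $h_f\le0$ vanishes at one point, it vanishes identically. So $h_f<0$ on $I$, which contradicts $h_f(\varphi)+h_f(\varphi+\pi)\ge0$.

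(b) If $P(Fe^{-cz})=0$, then $P(f)$ is tame and small at a point. Apply (a).

(c) Fix representatives with $R=1$ near some $\varphi\in I$. By (a) there are $z_n\to\infty$ of argument $\varphi$ with $\log|uv(z_n)|=o(|z_n|)$. Near $\zeta=1$ the subharmonic functions $|z_n|^{-1}\log|u(z_n\zeta)|$ are at most $o(1)$, and they tend to $0$ at $\zeta=1$. By compactness and the maximum principle, they tend to $0$ in $L^1_{\rm loc}$, and so do their gradients \cite[Theorems 3.2.12, 3.2.13]{Hor}. The same holds for $v$. So along some sequence $|u|$ and $|v|$ are $e^{o(|z|)}$, while $u'/u$ and $v'/v$ tend to $0$. The relation holds up to an exponentially small error, so $\omega=0$. \qed
\end{proof}

By Watson's classical lemma, a holomorphic function on the sector over such an $I$ which is $0$ as an asymptotic function vanishes identically.

\subsection{A criterion for hypertranscendence}

Throughout, $\varepsilon>0$ is small and
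\[
I_+=(-\tfrac\pi2-\varepsilon,\tfrac\pi2),\qquad I_-=(-\tfrac\pi2,\tfrac\pi2+\varepsilon).
\]
Let $f^\pm=(f_1^\pm,\dots,f_s^\pm)$ be tame on $I_\pm$. Suppose that near $\varphi=0$
\begin{equation}\label{jump}
f_i^-=\Phi_i(f^+,Z)=\frac{P_i(f^+,Z)}{Q_i(f^+,Z)},\qquad Z=e^{-z}.
\end{equation}
Here $P_i,Q_i$ are polynomials in $f^+$ and in finitely many powers $Z^\omega$, $\omega>0$, and they reduce to $f_i^+$ and $1$ at $Z=0$. Let $\Gamma\ni0$ be the additive semigroup generated by these $\omega$. The notation $[[Z]]$ refers to series with exponents in $\Gamma$, with $Z'=-Z$. Such a series is \emph{rational} if it is a quotient of two finite sums. Its \emph{degree} is then the difference of their top exponents.

Let $A$ be the differential $\C$-algebra generated by $f^+$. It is reduced, because $h_{f^n}=nh_f$. So any given nonzero element of $A$ lies outside some minimal prime $\mathfrak p$. Fix a minimal prime and let $K$ be the fraction field of $A/\mathfrak p$.

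\begin{prop}\label{crit}
The field $K$ is a differential field, and $f^+\mapsto\Phi(f^+,Z)$ defines a differential automorphism $\Sigma$ of $K[[Z]]$ fixing $Z$. Let $a\ne0$ in $K$ be a polynomial in $f^+$, and suppose that it is D-algebraic. Then:
\begin{enumerate}
\item[(a)] the degrees of the rational series $\Sigma^n(a)$, $n\ge0$, are bounded in absolute value;
\item[(b)] if $\omega$ is the least positive element of $\Gamma$ and $\Sigma=1+Z^\omega\delta+\cdots$, then $\exp(Z^\omega\delta)(a)$ is rational.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction of $\Sigma$.} Suppose a finite sum $\sum a_\omega e^{-\omega z}$ with $a_\omega\in A$ vanishes near $\varphi=0$. Its lowest coefficient is small at $0$, hence zero by Lemma \ref{watson}(a). So all its coefficients vanish.

Now let $P$ be a differential polynomial with $P(f^+)=0$. Then $P(f^-)$ is tame on $I_-$ and small at $0$, so it is zero. By the previous remark, $P(\Phi(f^+,Z))=0$ in $A[[Z]]$. Thus $\Sigma:A\to A[[Z]]$ is a well defined differential homomorphism, equal to the identity at $Z=0$.

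If $b\in\mathfrak p$, then $cb=0$ for some $c\notin\mathfrak p$. Differentiating gives $b'\in\mathfrak p$. Also $\Sigma(c)\Sigma(b)=0$ in the domain $(A/\mathfrak p)[[Z]]$, where $\Sigma(c)\ne0$, so $\Sigma(b)\in\mathfrak p[[Z]]$. Therefore the derivation and $\Sigma$ pass to $K$.

\emph{Constants.} Suppose $b=b_1/b_2\in K^*$ satisfies $b'=\omega b$. Choose $c\notin\mathfrak p$ annihilating $b_1'b_2-b_1b_2'-\omega b_1b_2$. Lemma \ref{watson}(c), applied to $cb_1$ and $cb_2$, gives $\omega=0$. Hence all constants in the field of generalized power series in $Z$ over $K$ lie in $K$.

\emph{Finite determinacy.} Choose an equation $P(a)=0$ of least order, and then of least degree. Its linearization $\mathcal L$ at $a$ is a nonzero operator over $K$. If two solutions of $P$ in $K[[Z]]$ have constant term $a$, the leading term $bZ^\omega$ of their difference solves $\mathcal L$. Solutions $bZ^\omega$ with distinct $\omega$ are independent over the constants, so only finitely many $\omega$ occur. Thus there is an $\Omega$ such that a solution with constant term $a$ is determined by its terms of exponent at most $\Omega$.

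\emph{An algebraic group.} Truncate all series above $\Omega$. The homogeneous components of $\Sigma-1$ then generate a finite dimensional nilpotent algebra $\mathfrak n$ of operators. The torus $\mathbb T=\operatorname{Hom}(\Z\Gamma,\C^*)$ rescales the $Z^\omega$ and acts by conjugation on the unipotent group $1+\mathfrak n$. The orbit $O$ of $\Sigma$ is irreducible and constructible, and $1$ lies in its closure.

The closures of the product sets $O^m$ therefore increase with $m$. They stabilize, for some $m$, at a closed subsemigroup $H$, which is then a subgroup. Since $O^m$ contains a dense open subset of $H$, we get $H=O^{2m}$. The group $H$ contains every $\Sigma^n$. It also contains $\exp(Z^\omega\delta)$, because its Lie algebra is $\mathbb T$-stable and contains $\log\Sigma$.

Let $g$ be $\Sigma^n$ or $\exp(Z^\omega\delta)$. After truncation, $g$ agrees with a product $g_1$ of $2m$ conjugates of $\Sigma$. Both are differential automorphisms, so $g(a)$ and $g_1(a)$ solve $P$. Hence $g(a)=g_1(a)$. The series $g_1(a)$ is obtained by composing $2m$ rescaled copies of $\Phi$. So it is rational, with a degree bounded independently of $g$. \qed
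\end{proof}

\begin{cor}\label{simple}
Let $f^\pm$ be units on $I_\pm$, and let $y_1\ne0$ and $y_2$ be tame on $I_+\cup I_-$. If $f^+=f^-(1+y_1e^{-\omega z})(1+y_2e^{-\omega z})$ near $\varphi=0$, with $\omega>0$, then neither $f^+$ nor $1/f^+$ is D-algebraic.
\end{cor}

\begin{proof}
Apply Proposition \ref{crit} to $(f^\pm,1/f^\pm,y_1,y_2)$, with $y_1\notin\mathfrak p$. Since $\Sigma$ fixes $y_1$ and $y_2$, we have $\deg\Sigma^n(f^+)\le-n\omega$. \qed
\end{proof}

\section{Asymptotic analysis}

\subsection{Rays}

Put $k^2=-E$. We use three changes of variables:
\[
\begin{array}{lllll}
\text{(A)}&V\sim x^d\text{ at }\infty,\ d\ge1:& x=k^{2/d}\xi,& z=k^{1+2/d},& q_0=1+\xi^d;\\
\text{(B)}&V\sim x^{-m}\text{ at }0,\ m\ge3:& x=k^{-2/m}\xi,& z=k^{1-2/m},& q_0=1+\xi^{-m};\\
\text{(C)}&V\text{ arbitrary}:& x=\xi,& z=k,& q_0=1.
\end{array}
\]
A function is D-algebraic in $E$ if and only if it is so in $z$. In each case \eqref{eq} becomes $\psi_{\xi\xi}=z^2q\psi$, where $q\to q_0$ locally uniformly away from the poles of $q_0$ and from finitely many \emph{cores}. In (A) the only core is $\xi=0$, where all poles of $V$ gather. In (B) there is none. In (C) the cores are the poles of $V$. Solutions are continued along paths which avoid the cores. The transfer matrix along a fixed path has exponential type in $z$.

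The function $w=\int\sqrt{q_0}\,d\xi$ is a flat coordinate, defined up to sign and translation, with cone angle $3\pi$ at the zeros of $q_0$. A \emph{ray of slope $\theta$} is a half-line $w=w_0-se^{i\theta}$, $s\ge0$, which avoids zeros and cores and tends to a pole of $q_0\,d\xi^2$. A ray thus fixes the sign of $w$.

These poles have order at least $3$, and we use their standard local structure \cite[\S7]{St}. A small perturbation of a ray is a ray. Near a pole, the rays of slope $\theta$ fall into consecutive sectors of the universal cover, called \emph{ends}. Rays of the same end can be deformed into each other, and consecutive ends are joined by lines of slope $\theta$. Put $I_\theta=\{|\varphi+\theta|<\pi/2\}$.

\begin{lem}\label{wkb}
A ray of slope $\theta$ determines, up to a factor, a solution whose Cauchy data are asymptotic functions on $I_\theta$, with $\psi_\xi/\psi\sim zw'$ at the origin of the ray. This solution is unchanged when the ray is deformed through rays. In case (A) it is one of the $\psi_j$.
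\end{lem}

\begin{proof}
Put $p=z\sqrt q$ and $\psi_\xi/\psi=p(1+y)/(1-y)$. Then
\begin{equation}\label{ric}
y'=-2py-\frac{p'}{2p}(1-y^2).
\end{equation}
Start with $y=0$ at distance $\ell$ along the ray, and move back to its origin. For large $z$ we have $\operatorname{Re}(p\,d\xi)\ge c|z||dw|$ and $|p'/p|\,|d\xi|\le C|dw|$ on the way. So the disc $|y|\le\frac12$ is invariant, and $y=O(1/z)$. Two solutions in that disc approach each other at the rate $e^{-c|z|s}$ over a length $s$. Letting $\ell$ grow defines the asymptotic function.

For two close rays, the solution started at distance $\ell$ on the first can be integrated along a straight segment to the point at distance $\ell/2$ on the second. It stays in the disc, so the two solutions agree up to $O(e^{-c\ell|z|/2})$. Compactness gives the invariance under deformation.

In case (A) the bounds hold on the whole ray. So the limit $\ell\to\infty$ exists for each large $z$, and it decays inside a Stokes sector. \qed
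\end{proof}

For each end $a$, choose a point from which rays of all slopes $|\theta|<\varepsilon$ go to $a$. Let $\psi_a$ be the associated solution, equal to $1$ at that point, and let $S_a$ be the branch of $w$ vanishing there. Integrating $\psi_\xi/\psi$ gives $\psi_a(\xi)\asymp e^{zS_a(\xi)}$ on $I_\theta$, whenever a ray of slope $\theta$ leads from $\xi$ to $a$. Multiplying $\psi_a$ by a pure function only adds a constant to $S_a$. Put $W_{ab}=\psi_a\wedge\psi_b$.

\begin{lem}\label{wr}
The following estimates hold on $I_\theta$.
\begin{enumerate}
\item[(a)] If a line of slope $\theta$ joins $a$ to $b$, then $W_{ab}\asymp e^{z(S_a+S_b)}$. The sum $S_a+S_b$ is constant near this line.
\item[(b)] If three such lines join $a,b,c$ pairwise and surround a single zero $t$, then $W_{bc}/(W_{ab}W_{ac})\asymp e^{-2zS_a(t)}$.
\item[(c)] If a half-line of slope $\theta$ leads from a core $o$ to $a$, and $M$ is the monodromy around $o$, then $\psi_a\wedge M\psi_a\preceq e^{2zS_a(o)}$.
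\end{enumerate}
\end{lem}

\begin{proof}
In (a), the two logarithmic derivatives are asymptotically opposite. For (b), evaluate the three exponents at $t$. For (c), compute on a circle of radius $\varrho$ around $o$. By Gronwall's inequality the monodromy along it is $O(e^{C\varrho|z|})$, with $C$ independent of $\varrho$. Let $\varrho\to0$. \qed
\end{proof}

In case (A), part (a) applies to consecutive ends. So we may keep the normalization $W_{j,j+1}=1$ in these estimates. Adding $\pi$ to $\varphi$ shifts the numbering of the ends by one, so any numbering of a given figure can be realized.

\subsection{Flips}

Replacing $(z,w)$ by $(e^{i\theta}z,e^{-i\theta}w)$ makes a given slope horizontal. Let $\sigma$ be a horizontal segment from a zero $t_1$ to a zero $t_2$, with no zero or core in between, and let $w(t_2)-w(t_1)=\omega/2>0$. Assume that the four other horizontal half-lines issuing from $t_1,t_2$ meet no further zero or core and tend to ends. Denote the ends on the left by $a$ (upper) and $b$ (lower), and those on the right by $\bar a$ (upper) and $\bar b$ (lower). We call this figure a \emph{flip}.

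\begin{lem}\label{flip}
The sides $W_{a\bar a},W_{b\bar b},W_{ab},W_{\bar b\bar a}$ are pure on $I_+\cup I_-$. The diagonal $W_{b\bar a}$ is pure on $I_+$, and $W_{a\bar b}$ is pure on $I_-$. Moreover
\[
W_{b\bar a}=\frac{W_{a\bar a}W_{b\bar b}}{W_{a\bar b}}\,(1+Y),\qquad Y=\frac{W_{ab}W_{\bar b\bar a}}{W_{a\bar a}W_{b\bar b}}\asymp e^{-\omega z}.
\]
This also holds if $t_2$ is a core and $\bar a,\bar b$ are the two determinations of the end to its right, except that $W_{\bar b\bar a}$ and $Y$ satisfy only the upper bounds $\preceq$.
\end{lem}

\begin{proof}
Four horizontal lines running close to the figure give the sides, and they persist for $|\theta|<\varepsilon$. A line of slope $\theta$ through the middle of $\sigma$ joins $b$ to $\bar a$ if $0<\theta<\varepsilon$, and $a$ to $\bar b$ if $-\varepsilon<\theta<0$. Apply Lemma \ref{wr}. The identity is \eqref{pl}. Evaluate the exponent of $W_{ab}$ at $t_1$ and the three others at $t_2$. The exponent of $Y$ is then $S_a(t_1)-S_a(t_2)+S_b(t_1)-S_b(t_2)=-\omega$. \qed
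\end{proof}

We call $W_{b\bar a}$ the \emph{positive diagonal}. Corollary \ref{simple} now gives the following rule.

\begin{itemize}
\item[$(\ast)$] Let $F\asymp e^{cz}$ on $I_+$ be the product of a function pure on $I_+\cup I_-$ and of the positive diagonals of one or two flips, with the same $\omega$ and $Y\neq0$. Then neither $Fe^{-cz}$ nor its inverse is D-algebraic.
\end{itemize}

\subsection{Reflection by a pole}

\begin{lem}\label{refl}
Let $a$ be a nontrivial pole of order at most $2$, with monodromy $M$. Let $k\to\infty$ along a half-line with $\operatorname{Re}(ke^{i\theta})>0$. Suppose that $\psi=e^{k(x-a)+o(k)}$ and $\psi'/\psi\sim k$ at $x=a-\varrho e^{i\theta}$, for each small $\varrho>0$. Then $\log|\psi\wedge M\psi|=o(k)$.
\end{lem}

\begin{proof}
Let $\phi_\pm=(x-a)^{1/2\pm\nu}(1+\cdots)$ be the Frobenius solutions, with $\operatorname{Re}\nu\ge0$. In the variable $s=k(a-x)$ the equation tends to a Bessel equation.

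If $2\nu\notin\Z$, then $\psi\wedge M\psi$ is a nonzero constant times $(\psi\wedge\phi_+)(\psi\wedge\phi_-)$. If $2\nu\in\Z$, it equals $c(E)(\psi\wedge\phi_+)^2$ for a polynomial $c$, and only $\phi_+$ is needed. We have $c\neq0$. For $\nu\in\frac12+\Z$ this is because $a$ is nontrivial. For $\nu\in\Z$ it is because the limiting Bessel equation has nonscalar monodromy.

Up to a power of $k$, the solution $\phi_\pm$ tends to a multiple of $\sqrt s\,I_{\pm\nu}(s)$, whose logarithmic derivative tends to $1$ as $s\to\infty$. So from a large fixed $|s|$ up to $x_1=a-\varrho e^{i\theta}$, it stays in the disc $|y|\le\frac12$ of \eqref{ric}, taken with $p\approx-k$. Hence $|\phi_\pm(x_1)|=e^{O(\varrho|k|)}$, and at $x_1$ the difference $\psi'/\psi-\phi_\pm'/\phi_\pm$ is of exact order $k$. This gives $\log|\psi\wedge\phi_\pm|=O(\varrho|k|)$ for large $k$, with a constant independent of $\varrho$. \qed
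\end{proof}

\begin{lem}\label{near}
Let $V=x^d+O(1/x)$ with $d\in\{1,2\}$. Let $x_0>0$ be large, let $\theta$ be small, and let $k\to\infty$ with $|\arg k|\le\pi/8$. If $x+e^{i\theta}\R_+$ contains no pole, then at $x$
\[
\psi_0'/\psi_0\sim-k,\qquad \psi_0(x)\sim\psi_0(x_0)e^{-k(x-x_0)}.
\]
Let $d=2$ and $\rho=(E-1)/2$. Normalize $\psi_0\sim x^\rho e^{-x^2/2}$ at $+\infty$, and let $\chi\sim|x|^\rho e^{-x^2/2}$ at $-\infty$. Then $\chi(-x_0)\sim\psi_0(x_0)$.
\end{lem}

\begin{proof}
Use \eqref{ric} in the variable $x$, with $p=-\sqrt{V+k^2}$. On such half-lines $p'/p^2=O(k^{-2})$, so $\psi_0'/\psi_0=-k+O(1/k)$ at bounded points. Integrating gives the first claim.

Let $r_1,r_2$ be the logarithmic derivatives of $\psi_0(x)$ and $\chi(-x)$ on $[x_0,\infty)$. Their difference $\Delta$ tends to $0$ at infinity and satisfies $\Delta'+(r_1+r_2)\Delta=V(x)-V(-x)=O(1/x)$. Also $\operatorname{Re}r_i\le-c(x+|k|)$. Hence $\Delta=O(1/(x(x+|k|)))$, and its integral tends to $0$. \qed
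\end{proof}

\section{Classification of potentials with closed form monodromy}

\subsection{Recovering a Darboux transformation}

\begin{prop}\label{darb}
Suppose $V-V_0=O(1/x)$. Suppose that all poles of $V$ and $V_0$ have order at most $2$, and that they are trivial away from one point $a$. Assume that for uncountably many $E$, some isomorphism between the two solution spaces near infinity commutes with $N$ and matches the lines $\C\psi_j$. Then $V$ is a Darboux transform of $V_0$.
\end{prop}

\begin{proof}
Write the isomorphism as $\phi\mapsto\mathsf A\phi+\mathsf B\phi'$. The functions $\mathsf A,\mathsf B$ are single valued, since $N$ generates both monodromy groups. They have moderate growth at the poles, which are regular singular points. They also have moderate growth at infinity, as one sees in the bases $(\psi_j,\psi_{j+1})$, because the exponential parts agree. So they are rational, with poles among those of $V$ and $V_0$. They satisfy
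\[
\mathsf A''+(V_0-V)\mathsf A+2(V_0-E)\mathsf B'+V_0'\mathsf B=0,\qquad \mathsf B''+2\mathsf A'+(V_0-V)\mathsf B=0.
\]
For infinitely many $E$ their degrees obey a common bound. With this bound, the equations form a finite linear system with coefficients in $\C[E]$. It therefore has a nonzero solution $\mathsf A=\sum\mathsf A_iE^i$, $\mathsf B=\sum\mathsf B_iE^i$. Take $\mathcal D=\sum(\mathsf A_i+\mathsf B_i\partial)(-\partial^2+V_0)^i$. \qed
\end{proof}

In the five cases below we assume that $V$ has closed form monodromy.

\subsection{Case 1: a pole of order $m\ge3$}

We show that this is impossible. Put the pole at $0$, let $M$ be its monodromy, and use (B). By the Schwarz--Christoffel formula, $w=\xi+O(\xi^{1-m})$ maps a neighbourhood of infinity onto the exterior of a regular $m$-gon whose vertices are the zeros. The angle at a vertex is $\pi+2\pi/m$ on the outer side and $2\pi-2\pi/m$ on the side of the pole. Both exceed $\pi$. So by Gauss--Bonnet, a line leaving the polygon never meets it again, and it tends to $\xi=0$ or $\xi=\infty$. In particular every edge gives a flip.

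Make the top edge horizontal, with left endpoint $t_1$. Let $L,R$ be the solutions attached to the two ends at $\xi=\infty$, taken above the polygon, with $S_L=w$ and $S_R=-w$. Lines passing above and below the polygon show that $W_0=L\wedge R$ and $W_1=ML\wedge R$ are units on $I_+\cup I_-$.

Fix $0<\theta<\varepsilon$, and follow the lines of slope $\theta$ coming from $R$, from top to bottom. Their other end is first $L$, then successive ends at $\xi=0$, and finally $ML$. It changes whenever the line passes a vertex visible from $R$. By \eqref{add} with pivot $R$, and Lemma \ref{wr}(b),
\[
L\wedge ML=W_0W_1\sum_tu_t,\qquad u_t\asymp e^{2zw(t)}\ \text{ on }I_+,
\]
where $t$ runs over these vertices. Likewise $R\wedge MR=W_0W_1\sum v_t$, with $v_t\asymp e^{-2zw(t)}$, over the vertices visible from $L$. By \eqref{trace},
\[
\tr M=\frac{W_0}{W_1}+\frac{W_1}{W_0}-W_0W_1\Big(\sum u_t\Big)\Big(\sum v_t\Big).
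\]

At $\varphi=-\pi/2-\varepsilon/2\in I_+$, the quantity $\operatorname{Re}(zw)$ is largest at $t_1$, and smallest at the vertex $t^*$ which is lowest for the slope $\theta$. So $F=W_0W_1u_{t_1}v_{t^*}\asymp e^{cz}$ dominates all other terms. By Lemma \ref{watson}(b), $Fe^{-cz}$ is D-algebraic.

For the flip of the top edge, $u_{t_1}=W_{ab}/(W_{a\bar a}W_{b\bar a})$ has the positive diagonal in its denominator. If $m$ is even, the symmetry $\xi\mapsto-\xi$ shows that the same holds for $v_{t^*}$ and the bottom edge. If $m$ is odd, $t^*$ is the only lowest vertex for all $|\theta|<\varepsilon$, so $v_{t^*}$ is pure on $I_+\cup I_-$. In both cases $1/F$ contradicts $(\ast)$.

\subsection{Case 2: two nontrivial poles}

This too is impossible. By Case 1, all poles have order at most $2$. After an affine change, the nontrivial poles on the real line are $0=a_1<\dots<a_r=\frac12$, with $r\ge2$. Use (C). Take $\varepsilon$ so small that lines of slope $|\theta|<\varepsilon$ through an interval containing the real poles miss all other poles. The difficulty is that the flips for collinear poles interact, so $(\ast)$ does not apply.

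Identify solutions with their germs just above the real axis. Let $M_j$ be the counterclockwise monodromy around $a_j$, of constant trace $\tau_j$. Put $P_i=M_i\cdots M_1$ and $P_0=1$. Let $L,R$ be the solutions of the left and right ends, with $S_L=x$ and $S_R=-x$. Put $L_i=P_iL$ and $R_i=P_iP_r^{-1}R$. These are the continuations of $L$ and $R$ passing below the axis up to the $i$-th gap. Define
\[
\begin{array}{lll}
W_i=L_i\wedge R,& u_j=\dfrac{L_{j-1}\wedge L_j}{W_{j-1}W_j},& v_j=\dfrac{R\wedge M_jR}{W_{j-1}W_j},\\[4mm]
W_i^-=L\wedge R_i,& u_j^-=\dfrac{L\wedge M_jL}{W^-_{j-1}W^-_j},& v_j^-=\dfrac{R_{j-1}\wedge R_j}{W^-_{j-1}W^-_j}.
\end{array}
\]
Lemma \ref{wr}, with $0<\theta<\varepsilon$, gives on $I_+$
\[
W_i\asymp1,\qquad u_j\preceq Z^{-2a_j},\qquad v_j\preceq Z^{2a_j}.
\]
With $-\varepsilon<\theta<0$ it gives the same estimates for the second row on $I_-$. Note that $W_0^-=W_r$ and $W_r^-=W_0$.

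Put $U_i=u_1+\dots+u_i$ and $H_i=v_{i+1}+\dots+v_r$, and define $U_i^-,H_i^-$ in the same way. Apply \eqref{add} to the four chains, indexed by $j$, given by $L_j$, $P_iP_j^{-1}L$, $P_iP_j^{-1}R$ and $R_j$, with pivots $R$, $R_i$, $L_i$ and $L$ respectively. This gives
\[
L\wedge L_i=W_0W_iU_i=W_0^-W_i^-U_i^-,\qquad R_i\wedge R=W_iW_rH_i=W_i^-W_r^-H_i^-.
\]
Then \eqref{pl} and \eqref{trace} yield
\begin{gather}
W_iW_i^-=W_0W_r(1+Y_i),\qquad Y_i=W_i^2U_iH_i,\notag\\
\tr P_r=\frac{W_0}{W_r}+\frac{W_r}{W_0}-W_0W_rU_rH_0,\label{trP}\\
W_{j-1}W_ju_jv_j=g_j:=\frac{W_j}{W_{j-1}}+\frac{W_{j-1}}{W_j}-\tau_j.\notag
\end{gather}

Set $W_i^*=W_0W_r/W_i^-$, $u_j^*=(W_r/W_j^*)^2u_j^-$ and $v_j^*=(W_0/W^*_{j-1})^2v_j^-$. These satisfy the same estimates on $I_-$. With $G_i=W_iW_i^*U_i$ and $J_i=W_iW_i^*H_i$, we obtain
\begin{equation}\label{map}
W_i^*=\frac{W_i}{1+Y_i},\qquad u_j^*=\frac{G_j-G_{j-1}}{(W_j^*)^2},\qquad v_j^*=\frac{J_{j-1}-J_j}{(W_{j-1}^*)^2}.
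\end{equation}
This has the form \eqref{jump} for the tuple $f^+=(W_i^{\pm1},Z^{2a_j}u_j,Z^{-2a_j}v_j)$. By Lemma \ref{refl}, the logarithms of $|u_1|$ and $|v_r/Z|$ are $o(k)$ for $k>0$. So their product is nonzero, and we choose $\mathfrak p$ not containing it.

The automorphism $\Sigma$ fixes $W_0$ and $W_r$. We claim that after applying $\Sigma^n$,
\[
\deg W_i=-n,\qquad \deg u_1=n>\deg u_j,\qquad \deg v_r=n+1>\deg v_l,
\]
for $0<i<r$, $j>1$ and $l<r$. This is clear for $n=0$. Assume it for $n$, and apply \eqref{map}. For $0<i<r$ we have $\deg U_i=n$ and $\deg H_i=n+1$. So $\deg Y_i=1$ and $\deg W_i^*=-n-1$. Moreover
\[
G_i=\frac1{H_i}-\frac1{H_i(1+Y_i)},\qquad J_i=\frac1{U_i}-\frac1{U_i(1+Y_i)}.
\]
Since $G_0=J_r=0$, this gives $\deg u_1^*=n+1$ and $\deg v_r^*=n+2$. For $1<j<r$, use
\[
\frac1{H_j}-\frac1{H_{j-1}}=\frac{v_j}{H_jH_{j-1}},\qquad \frac1{U_{j-1}}-\frac1{U_j}=\frac{u_j}{U_{j-1}U_j}.
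\]
These have degrees less than $-n-1$ and $-n$ respectively. So $\deg u_j^*<n+1$ and $\deg v_j^*<n+2$. Finally, $G_r=W_r^2U_r$ and $J_0=W_0^2H_0$ give $\deg u_r^*=n$ and $\deg v_1^*=n+1$. The claim follows.

In \eqref{trP}, the coefficients of the extreme powers $Z^{-1}$ and $Z$ are $-W_0W_rZu_rv_1$ and $-W_0W_ru_1v_r/Z$. Apply Lemma \ref{watson}(b) at $\varphi=0$ and at $\varphi=-\pi/2-\varepsilon/2$. Both coefficients are D-algebraic, and so is their product
\[
\frac{W_0W_r\,g_1g_r}{W_1W_{r-1}}
\]
in $K$. By the claim, its image under $\Sigma^n$ has degree $4n$ for $n\geq1$. This contradicts Proposition \ref{crit}(a).

\medskip
From now on, $V$ has at most one nontrivial pole $a$, and all its poles have order at most $2$. If there is no nontrivial pole, we put $a=0$.

\subsection{Case 3: $d\ge3$ or $d=1$}

Use (A), first with $d\ge3$. By the Schwarz--Christoffel formula, the flat surface contains a regular $d$-gon centred at the core, whose vertices are the zeros. Each edge is glued to a half-plane bounded by the line of that edge. A line leaving the polygon stays in one of these half-planes. So every chord which avoids the core gives a flip.

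A line cutting off $g$ vertices from the core joins two ends whose numbers differ by $g+1$. Indeed, this is true for $g=0$, and passing a vertex replaces one end by the next. Thus the diagonals of an edge are $\pm C_j$. The diagonals of a chord spanning two edges are $\pm(T_j-1)$, provided $d\ge5$. In particular no $C_j$ vanishes identically.

For $d\ge5$, the rule $(\ast)$ shows at once that $T_j$ is hypertranscendental. For smaller $d$, note that when $e$ is odd,
\[
C_jC_{j+e}=T_jT_{j+1}^{-1}\cdots T_{j+e-1}
\]
is D-algebraic. Let $\pm C_j$ be the positive diagonal of an edge. If $d=4$, then $\pm C_{j+3}$ is that of the opposite edge. If $d=3$, then $\pm C_{j+5}$ is that of the same edge on the next sheet of the cover. Both contradict $(\ast)$. So $d\ge3$ is impossible.

Let $d=1$, and translate so that $V=x+O(1/x)$. The segment from the zero $\xi=-1$ to the core gives a flip, with ends $\bar a,a,b,\bar b$ numbered $0,1,2,3$. Its diagonals are $\pm C_1,\pm C_2$, so again no $C_j$ vanishes identically. Here $Y=W_{0,3}$ is a nonzero multiple of $\psi_0\wedge N\psi_0$.

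If the pole $a$ is nontrivial, then $Y\ne0$ by Lemmas \ref{near} and \ref{refl}. The next sheet has positive diagonal $\pm C_4$, and $C_1C_4$ contradicts $(\ast)$. So all poles are trivial and $N=1$. The lines $\C\psi_j$ then form a periodic triple of distinct lines, as for $V_0=x$. Any two such triples are isomorphic. By Proposition \ref{darb}, $V$ is classical.

\subsection{Case 4: $d=2$}

Shift $x$ and $E$ so that $V=x^2+O(1/x)$. Then $\mu=-\Lambda$ in \eqref{mu}, where $\Lambda=e^{-i\pi E}$.

Use (A). The two zeros are joined by a segment through the core. Make it horizontal, with the core at $w=0$ and the zeros at $w=\pm\omega/2$. Number the upper right, upper left, lower left and lower right ends $0,1,2,3$. Rescale the $\psi_j$ so that $S_1=w$. The conditions $W_{j,j+1}=1$ then give
\[
S_j(0)=-\omega,\ \omega,\ 0,\ 0,\ \omega,\ -\omega,\ 2\omega,\ -2\omega\qquad\text{for } j=-2,\dots,5.
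\]
In particular $\Lambda\asymp e^{-2\omega z}$. The line of slope $\theta$ through the core joins the even ends if $\theta>0$, and the odd ends if $\theta<0$. Apply Lemma \ref{wr} to it and to its neighbours on both sides:
\[
\begin{array}{lllll}
\text{on }I_+:&C_1\asymp e^{\omega z},&C_3\asymp e^{3\omega z},&W_{0,4}\preceq e^{2\omega z},&W_{-2,2}\preceq1,\\
\text{on }I_-:&C_0\asymp e^{\omega z},&C_2\asymp e^{-\omega z},&W_{-1,3}\preceq1,&W_{1,5}\preceq e^{-2\omega z}.
\end{array}
\]
So $\lambda=C_1/(\Lambda C_3)$ is a unit on $I_+$, and $\lambda^-=C_4/(\Lambda C_2)$ is a unit on $I_-$. The functions
\[
B_1=\frac{W_{0,4}}{C_3},\quad B_3=\frac{W_{-2,2}}{C_1},\qquad B_1^-=\frac{W_{-1,3}}{C_0},\quad B_3^-=\frac{W_{1,5}}{C_2}
\]
are $\preceq e^{-\omega z}$, the first two on $I_+$ and the last two on $I_-$. By \eqref{cont} and \eqref{mu},
\begin{equation}\label{osc}
\begin{gathered}
T_1=1+B_1+\Lambda\lambda=1+B_1^-+\Lambda/\lambda^-,\\
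T_3=1+B_3+\Lambda/\lambda=1+B_3^-+\Lambda\lambda^-,\qquad \lambda^-=\lambda T_3/T_1.
\end{gathered}
\end{equation}

Put $b_i=B_ie^{\omega z}$ and $\Lambda_0=\Lambda e^{2\omega z}$. Then \eqref{osc} has the form \eqref{jump} for $f^+=(\lambda^{\pm1},b_1,b_3,\Lambda_0^{\pm1})$. The terms of first order in $Z^\omega$ are
\[
\delta\lambda=\lambda(b_3-b_1),\qquad \delta b_1=-\delta b_3=\Lambda_0(\lambda-1/\lambda),\qquad\delta\Lambda_0=0.
\]
The function $\lambda=T_1/(\Lambda T_2)$ is D-algebraic. By Proposition \ref{crit}(b), $\lambda(s)=\exp(s\delta)\lambda$ lies in $K(s)$. It solves the pendulum equation
\[
\frac{d^2}{ds^2}\log\lambda(s)=-2\Lambda_0\big(\lambda(s)-1/\lambda(s)\big).
\]
As $s\to\infty$ the left side tends to $0$, so $\lambda(s)\to\pm1$. If $\lambda(s)\mp1$ had exact order $s^{-l}$, the two sides would have orders $s^{-l-2}$ and $s^{-l}$. Hence $\lambda(s)$ is the constant $\pm1$, and $b_1=b_3$ in $K$. This holds for every minimal prime, hence in $A$, hence identically in $E$. Thus
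\begin{equation}\label{sym}
\lambda=\lambda^-=\pm1,\qquad B_1=B_3,\qquad C_{j+2}=(\lambda\Lambda)^{(-1)^j}C_j .
\end{equation}

We now use Lemma \ref{near}, with its normalization of $\psi_0$, so that $\psi_2=-e^{i\pi\rho}\chi$. First, $1/\lambda=(\psi_2\wedge N\psi_0)/(\psi_2\wedge\psi_0)$ is the quotient of the Wronskians of $\chi$ and $\psi_0$ along lines passing below and above $a$. These two Wronskians are asymptotically equal, so $\lambda=1$.

Next, $B_1=B_3$ becomes $\chi\wedge N\chi=-\psi_0\wedge N\psi_0$. If the pole $a$ is nontrivial, Lemmas \ref{refl} and \ref{near} give
\[
|\psi_0\wedge N\psi_0|=|\psi_0(x_0)^2e^{2k(x_0-a)}|\,e^{o(|k|)},\qquad |\chi\wedge N\chi|=|\psi_0(x_0)^2e^{2k(x_0+a)}|\,e^{o(|k|)}
\]
on every half-line with $|\arg k|\le\pi/8$. Therefore $a=0$.

Finally, \eqref{trace} for $\psi_0$ and $\psi_2$ gives $B_1B_3=\Lambda(2-\tr N)$, and $\tr N$ is constant. Hence
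\begin{equation}\label{T2}
T_1=1+\beta e^{-i\pi E/2}+e^{-i\pi E},\qquad\beta^2=2-\tr N,
\end{equation}
for a constant $\beta$.

The potential $V_\nu=x^2+(\nu^2-\frac14)/x^2$ is even, so it satisfies \eqref{sym} with $\lambda=1$. It therefore satisfies \eqref{T2}, with a constant $\beta(\nu)$ which is entire in $\nu$ and has square $4\cos^2\pi\nu$. So $\beta(\nu)$ takes every complex value, and we choose $\nu$ with $\beta(\nu)=\beta$. Whenever $T_1\ne0$, the $C_j$ of $V$ and of $V_\nu$ agree after a change of normalization, and $\mu$ is the same. By Proposition \ref{darb}, $V$ is classical.

\subsection{Case 5: $V(\infty)=0$}

Write $V=c/x+O(1/x^2)$. Let $\alpha$ be the coefficient of $(x-a)^{-2}$ in $V$, or $\alpha=0$ if there is no nontrivial pole. Put $V_0=c/(x-a)+\alpha/(x-a)^2$. The two potentials have the same $\tr N$ and the same $\mu=-e^{i\pi c/k}$. From $\tr N=N\psi_0\wedge\psi_1+\psi_0\wedge N\psi_1$ we get
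\begin{equation}\label{T1}
T_1=1+\mu\tr N+\mu^2.
\end{equation}
If $T_1\not\equiv0$, the $C_j$ of $V$ and $V_0$ agree after a change of normalization wherever $T_1\neq0$. If $T_1\equiv0$, then for each potential some $C_j$ vanishes identically. Turning $E$ around $0$ shifts $j$ by one, so all $C_j$ vanish. In both cases Proposition \ref{darb} shows that $V$ is classical.

\subsection{Proof of Theorem \ref{main} and Corollary \ref{iso}}

Cases 1 to 5 prove that (i) implies (iii). Clearly (ii) implies (i).

Assume (iii). The kernel of $\mathcal D$ is finite dimensional. So for all but finitely many $E$, the operator $\mathcal D$ maps the solutions for $V_0$ bijectively to those for $V$. Having rational coefficients, it preserves monodromy and subdominant solutions. Hence $V$ and $V_0$ have the same invariants.

For $V_0=x$ these are constant, by translation. In the other cases the trace of a word is a polynomial in $\mu^{\pm1}$ and the $C_j$. It does not depend on the normalization, so it is a polynomial in $\mu^{\pm1}$ and the products $C_iC_j$ with $i-j$ odd. By \eqref{mu} and \eqref{sym}, each such product is $\pm T_1$ times a power of $\mu$. Now \eqref{T2} and \eqref{T1} give (ii).

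The same formulas show that the invariants are constant exactly when $V_0=x$ or $V_0=\alpha/x^2$. A Darboux transformation factors into first order steps, each given by an eigenfunction with rational logarithmic derivative \cite{Ob,GGM}. The Airy equation has no such solution, so $x$ is its own only transform. The resulting list is the list of bispectral potentials in \cite{DG}. This proves Corollary \ref{iso}. \qed

\section{Examples}

\noindent\textbf{Anharmonic oscillators}\\
We prove Theorem \ref{levels}. Rescale so that $V$ is monic, and use (A). There is now no core, so every chord of the polygon gives a flip.

For $E>0$, the real segment between the two real zeros is a diameter. Make it horizontal, in such a way that $E>0$ corresponds to $\varphi=\pi/2$. The solutions subdominant on the two real half-axes are then $\psi_b$ and $\psi_{\bar a}$. So the eigenvalues are the zeros of $W_{b\bar a}$. The sides and $W_{a\bar b}$ are pure near $\varphi=\pi/2$. By Lemma \ref{flip}, the large eigenvalues are thus the solutions of $Y=-1$. With a suitable sign, the function $\mathcal N(E)=\pm(2\pi i)^{-1}\log Y$ satisfies $\mathcal N(E_n)=n+\text{const}$ for large $n$.

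The lines defining $W_{a\bar a}$ and $W_{b\bar b}$ persist for $|\theta|<\pi/d$. At the slope $-\pi/d$ they are the positive diagonals of two opposite chords, each spanning $d/2-1$ edges. The two other sides join consecutive ends and remain pure. By $(\ast)$, $Y$ is hypertranscendental.

Put $\eta=k^{-2/d}$. Then $q$ is a polynomial in $\eta$, and $z$ is a constant times $\eta^{-(d+2)/2}$. Near a point where $q_0\ne0$, carry out the construction of Lemma \ref{wkb} with segments of a fixed small length. For every direction of $\eta$ it gives a bounded function $z^{-1}\psi_\xi/\psi$. These functions differ from one another, and from those given by full rays, by $O(e^{-c|z|})$.

By the Ramis--Sibuya theorem \cite[Chapter 6]{Lo}, they have a common Gevrey expansion in $\eta$ of order $2/(d+2)$, locally uniformly in $\xi$. Functions with such expansions are stable under products, differentiation and analytic substitution. Those whose expansion is zero are $O(e^{-c|z|})$. Now $\log Y$ is a finite sum of integrals of logarithmic derivatives and of logarithms of quotients of their differences. So $z^{-1}\log Y$ has such an expansion on the union of the $I_\theta$ with $|\theta|<\pi/d$. This union has length greater than $\pi$.

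If the expansion of $\log Y$ satisfied a differential equation $P$, then $P(\log Y)$ would be exponentially small, hence zero by Watson's lemma. So this expansion is not D-algebraic. Its inversion gives a real Puiseux series $\hat E(t)$ in $1/t$ with $E_n\sim\hat E(n)$ to all orders, and $\hat E$ is not D-algebraic either.

Suppose that $f$ lies in a Hardy field and that $f(n)=E_n$ for infinitely many $n$. Enlarge the field so that it contains $\R$ and the rational powers of $t$ \cite{Ro}. In a Hardy field, a bound by a power of $t$ which holds along a sequence holds for all large $t$, and such bounds can be differentiated. So $f$ and all its derivatives have the expansions given by $\hat E$. Any differential equation for $f$ would then hold for $\hat E$, which is impossible. \qed

\medskip\noindent\textbf{Potentials of Heun type}\\
Comparing the first two coefficients in the intertwining relation shows that $V-V_0$ is the derivative of a rational function. So $x^2+b/x+\alpha/x^2$, the radial potential of two charges in a harmonic trap, is not classical for $b\ne0$. Neither is the Cornell potential $x+b/x+\alpha/x^2$ for $(b,\alpha)\ne(0,0)$. In both cases some $T_j$ is hypertranscendental. For $V=x^{-4}+\alpha/x^2$ the equation is Mathieu's, and Case 1 shows that its discriminant is hypertranscendental in the coupling, for every $\alpha$.

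\medskip\noindent\textbf{A deformation of Combot's oscillator}\\
Consider
\[
V=x^2+\frac{b}{2x^2+1}+\frac{c}{(2x^2+1)^2}.
\]
For $(b,c)=(8,-16)$ this is, up to a constant, the anharmonic example solved in \cite{Co}. By parity, its two poles are both trivial or both nontrivial. So whenever they are not trivial, the trace of the monodromy around them is hypertranscendental, by Case 2.

\section{Conclusion}

For rational potentials there is no intermediate level of solvability of the monodromy. Either all invariants are elementary, or one of them satisfies no algebraic differential equation. The families found in \cite{Co} therefore remain complete when rigid eigenfunctions are replaced by the much weaker requirement of closed form monodromy.

Two questions are left open. Theorem \ref{main} concerns the monodromy data as a whole, and we have treated an individual spectrum only for polynomial potentials on the line. It would be interesting to extend Theorem \ref{levels} to every self-adjoint problem with a nonclassical rational potential. We also expect the invariants of nonclassical potentials to stay hypertranscendental over the field generated by Gamma functions of algebraic arguments, but we have not proved this.

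\end{document}
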